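\documentclass[10pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathcal T}
\newcommand{\m}{\mathbf m}
\newcommand{\CE}{\mathscr F}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Partial regularity and the Chapman--Enskog expansion for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every solution of the hard-sphere Boltzmann equation with Knudsen number $\eps$ that lies below a fixed Gaussian and stays away from vacuum agrees pointwise with its Chapman--Enskog expansion, up to any power of $\eps$, outside a space-time set of measure $O(\eps^{1-\eta})$, for any $\eta>0$. No smoothness, smallness or symmetry is assumed, and no initial or boundary data are prescribed. In particular the result applies after shocks have formed. It rests on an interior estimate for solutions of small oscillation, which needs no further hypothesis.
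\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}
We study the Boltzmann equation for hard spheres,
\begin{equation}\label{eq:B}
\eps\,(\partial_tF+v\cdot\nabla_xF)=Q(F,F),\qquad z=(t,x)\in\R^4,\quad v\in\R^3,
\end{equation}
where $\eps>0$ is the Knudsen number and $Q(f,g)=Q^+(f,g)-\frac12(f\nu_g+g\nu_f)$, with
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\,f(v')g(v_*')\dd\omega\dd v_*,\qquad
\nu_f(v)=2\pi\int_{\R^3}|v-v_*|f(v_*)\dd v_* .
\]
Here $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. Solutions are understood in the sense of distributions, for $z$ in a Euclidean ball $B_R\subset\R^4$. We measure functions of $v$ by
\[
|g|_a=\esssup_v e^{a|v|^2}|g(v)|.
\]

The hydrodynamic fields of $F$ are $\m F=\int(1,v,|v|^2)F\dd v$. Let $M_U$ be the Maxwellian with $\m M_U=U$, let $T(U)$ be its temperature, and put $\mathcal U_a=\{U:4aT(U)<1\}$. The Chapman--Enskog procedure, recalled in Section~\ref{sec:CE}, produces universal differential operators $\CE_0[U]=M_U,\ \CE_1[U],\ \CE_2[U],\dots$ such that, formally,
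\begin{equation}\label{eq:normal}
F\sim\sum_{n\ge0}\eps^n\CE_n[U],\qquad U=\m F .
\end{equation}
The successive truncations give the Euler, Navier--Stokes--Fourier and Burnett equations. A solution that obeys \eqref{eq:normal} is called \emph{normal}.

The formal derivation assumes that $F$ is smooth and varies slowly on the scale $\eps$. A general solution has neither property: compressible flows develop shocks, and \eqref{eq:B} propagates singularities \cite{BD}. In the classical picture, which goes back to Grad \cite{Grad}, a general solution should nevertheless be normal outside thin initial, boundary and shock layers. Whether solutions do enter the hydrodynamic regime is the third of the three questions into which Gorban and Karlin divide this part of Hilbert's sixth problem \cite[Section 1.1]{GK}. They record it as open outside the low Mach number limit. Our goal is to prove Grad's picture, to all orders, for all solutions with Gaussian upper bounds and no vacuum.

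Since $\m F$ need not be differentiable, we average it over one mean free path. A \emph{mollifier of order $N$} is a function $\phi\in C_c^\infty(B_1)$ with $\int\phi=1$ and $\int z^\alpha\phi=0$ for $1\le|\alpha|\le N$. We set
\[
U^\eps=\eps^{-4}\phi(\cdot/\eps)*\m F .
\]

\subsection{Assumptions and results: the near-equilibrium case}
The first result is stated in units of the mean free path, so that $\eps=1$. It says that small oscillation by itself forces slow variation.

\begin{theorem}[Interior estimate]\label{thm:near}
Let $a>0$, $\eta\in(0,1)$ and $N\ge1$. Let $\mathcal K\subset\mathcal U_a$ be compact and let $\phi$ be a mollifier of order $N$. There are $C,\lambda_0>0$, depending only on these data, with the following property. Suppose $F$ solves \eqref{eq:B} with $\eps=1$ in $B_R$, that $|F-M_{\bar U}|_a\le\delta$ in $B_R$ for some $\bar U\in\mathcal K$, and that
\[
\lambda:=(\delta+R^{-1/2})^{1-\eta}\le\lambda_0 .
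\]
Then $U=\phi*\m F$ satisfies, at almost every $z\in B_{R/2}$,
\begin{align}
|\partial^\alpha U|&\le C\delta\lambda^{|\alpha|}\qquad(1\le|\alpha|\le N+1),\label{eq:n1}\\
\Big|F-\sum_{n=0}^N\CE_n[U]\Big|_{a/2}&\le C\delta\lambda^{N+1},\label{eq:n2}\\
\big|F-M_U-\CE_1[U]\big|_{a/2}&\le C\lambda^{1/2}\esssup_{B_{\lambda^{-1/2}}(z)}|F-M_U|_{a/2}+C\delta\lambda^{1+N/2}.\label{eq:n3}
\end{align}
\end{theorem}

Heuristically, both terms in $\lambda$ are needed: a shock of strength $\delta$ has thickness $\delta^{-1}$, and a sound wave of wavelength $R^{1/2}$ survives over a distance $R$.

Because no boundary condition enters, the theorem applies to solutions whose boundary layers are not understood. Here is one example.

\begin{corollary}\label{cor:steady}
Let $F$ be the steady solution of \eqref{eq:B} in a bounded $C^3$ domain, with diffuse reflection at wall temperature $1+\eps\vartheta_w$ and no external force, constructed in \cite[Theorem 1.1]{EGKM} for small $\vartheta_w$. For every $N\ge1$ and $\eta>0$, on every compact subset of the domain and for small $\eps$,
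\[
\Big|F-\sum_{n=0}^N\eps^n\CE_n[U^\eps]\Big|_{1/10}\le C\eps^{1+N/2-\eta}.
\]
\end{corollary}

Indeed, the cited theorem gives $|F-M|_{1/5}\le C\eps^{1/2}$, where $M$ is the standard Maxwellian. After rescaling, Theorem~\ref{thm:near} applies with $\delta\approx\eps^{1/2}$ and $R\approx\eps^{-1}$.

\subsection{Assumptions and results: the far-from-equilibrium case}
We now drop all smallness and assume only that, for some $\Lambda\ge1$,
\begin{equation}\label{eq:H}
0\le F\le\Lambda e^{-|v|^2/\Lambda},\qquad\int_{\R^3}F\dd v\ge\Lambda^{-1}.
\end{equation}

\begin{theorem}[Partial regularity]\label{thm:far}
Let $\Lambda\ge1$ and $a=1/(20\Lambda)$. There are $\gamma,C_0>0$, depending only on $\Lambda$, such that the following holds. Let $\eps\in(0,1]$ and let $F$ solve \eqref{eq:B} and satisfy \eqref{eq:H} in $B_1$. For every $\kappa\in(0,1)$ there is a union $\Sigma$ of at most $C_0\kappa^{-\gamma}\eps^{-3}$ balls of radius $\eps$, so that
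\[
|\Sigma|\lesssim\eps\kappa^{-\gamma},
\]
with this property. If $N\ge1$, $\phi$ is a mollifier of order $N$ and $\kappa\le\kappa_0(\Lambda,N,\phi)$, then at almost every $z\in B_{1/2}\setminus\Sigma$,
\begin{align}
\eps^{|\alpha|}|\partial^\alpha U^\eps|&\le C\kappa^{|\alpha|}\qquad(1\le|\alpha|\le N+1),\label{eq:f1}\\
\Big|F-\sum_{n=0}^N\eps^n\CE_n[U^\eps]\Big|_a&\le C\kappa^{N+1},\label{eq:f2}\\
\big|F-M_{U^\eps}-\eps\CE_1[U^\eps]\big|_a&\le C\kappa^{1/2}\esssup_{B_{\eps\kappa^{-1/2}}(z)}|F-M_{U^\eps}|_a+C\kappa^{1+N/2},\label{eq:f3}
\end{align}
where $C=C(\Lambda,N,\phi)$.
\end{theorem}

The choice $\kappa=\eps^{\eta/\gamma}$ gives the statement announced in the abstract.

\begin{corollary}\label{cor:far}
For all $\Lambda\ge1$ and $\eta,k>0$ there is $N$ such that, for small $\eps$, every solution of \eqref{eq:B} satisfying \eqref{eq:H} in $B_1$ obeys
\[
\Big|F-\sum_{n=0}^N\eps^n\CE_n[U^\eps]\Big|_a\le\eps^k
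\]
in $B_{1/2}$, outside a set of measure at most $C\eps^{1-\eta}$.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The power of $\eps$ in the bound for $|\Sigma|$ is optimal. A fixed weak shock profile \cite{CN,LY} gives solutions that satisfy \eqref{eq:H} uniformly in $\eps$. For these, $U^\eps$ is a fixed non-constant function of $(x_1-ct)/\eps$. Hence for small $\kappa$ the bound \eqref{eq:f1} fails on a slab of width comparable to $\eps$. We have not optimised $\gamma$.
\item The moments of $\eps\CE_1$ are the Navier--Stokes stress and the Fourier heat flux. So \eqref{eq:f3} says that outside $\Sigma$ the laws of Newton and Fourier hold with an error that is small relative to the local departure from equilibrium, up to an arbitrarily high power of $\kappa$.
\item Theorem~\ref{thm:far} is conditional on \eqref{eq:H}. We do not derive these bounds from initial data. Nor do we claim that $U^\eps$ converges to a solution of the Euler equations, since $\kappa/\eps$ is large and the fields may oscillate.
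\end{enumerate}
\end{remark}

\subsection{Contribution}
For a general bounded solution, the $H$-theorem shows that $F$ is close to a local Maxwellian on average. This is the term $n=0$ of \eqref{eq:normal}. We obtain all the terms, pointwise, together with an optimal bound in $\eps$ on the set where they fail. To our knowledge, Theorem~\ref{thm:far} is the first justification of \eqref{eq:normal} for multi-dimensional flows of large amplitude that requires no regularity of the flow. Theorem~\ref{thm:near} shows that the cutoff Boltzmann equation, which is not smoothing, does smooth near equilibrium up to errors of infinite order.

\subsection{Previous Literature Results}
The known justifications of hydrodynamic expansions begin with a given fluid solution and construct a Boltzmann solution near it. For smooth Euler flows this was done by Caflisch \cite{Caf} and, with an initial layer, by Lachowicz \cite{Lac}. The diffusive expansion was justified to all orders by Guo \cite{Guo06}. For steady flows in general domains, Esposito, Guo, Kim and Marra \cite{EGKM} prove the incompressible limit, and they explain why boundary singularities obstruct expansions of higher order.

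Results that include shocks concern planar waves; see Yu \cite{Yu}, Huang, Wang, Wang and Yang \cite{HWWY}, and Choe, Kang and Kim \cite{CKK}. We also mention the recent preprint \cite{GD} on the gas-dynamic limit. General weak solutions are treated by Golse and Saint-Raymond \cite{GSR}, at low Mach number and in a weak topology. All these works identify a limiting flow, which we do not.

Imbert and Silvestre \cite{IS} prove smoothness conditional on macroscopic bounds. Their theorem concerns kernels without cutoff at fixed Knudsen number, and it relies on the diffusion in $v$, which is absent here. In form, Theorem~\ref{thm:far} is closer to the partial regularity theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, with entropy production in place of energy dissipation.

Several of our tools are borrowed.
\begin{itemize}
\item We measure regularity by the distance to smooth approximants and improve it by comparison with a frozen operator. This is Campanato's method \cite{Cam}; a higher-order kinetic version is in \cite{Loh}. Running it only above a microscopic scale is the idea of large-scale regularity in homogenisation \cite{AL,AKM}.
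\item The splitting of the linearised operator comes from \cite{Caf,GMM}, and the double use of Duhamel's formula from \cite{Guo10}.
\item Entropy production was used to control $\log F$ in \cite{Des}, and the rigidity of local Maxwellians is exploited in \cite{DV}.
\item Appendix~\ref{app:lower} uses the compactness of the gain term \cite{Lio} and the spreading argument of \cite{PW,Mou}.
\end{itemize}

\subsection{Strategy}
We freeze the collision operator at a constant Maxwellian. The resulting linear operator has an inverse of size $\lambda^{-2}$ on space-time frequencies above $\lambda$. The size is only $\lambda^{-1}$ on sources that carry no mass, momentum or energy, and the nonlinear term is such a source.

We then approximate the solution by functions of low frequency. The collision operator only doubles the frequency of an approximant. So the high-frequency part of the nonlinear term is bounded by $\delta$ times the current error, and each step reduces the error by a factor $\delta/\lambda+1/(R\lambda^2)$. After finitely many steps the solution is slowly varying up to a negligible error, and the formal Chapman--Enskog computation becomes rigorous.

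Far from equilibrium, we show that small entropy production in a large ball forces small oscillation, at a polynomial rate. The $H$-theorem bounds the number of balls where this fails.

Section~\ref{sec:prelim} collects facts on the collision operator, and Section~\ref{sec:tools} contains the two basic estimates. The iteration is carried out in Section~\ref{sec:decay}. Sections~\ref{sec:near} and~\ref{sec:far} prove Theorems~\ref{thm:near} and~\ref{thm:far}.

\subsection{Notation}
From now on $\eps=1$, except where stated. We write $\T=\partial_t+v\cdot\nabla_x$ and $\jv=(1+|v|^2)^{1/2}$. The symbols $\partial^\alpha$, $\nabla$ and $*$ refer to the variable $z$. The \emph{spectrum} of a function is the support of its Fourier transform in $z$, with dual variable $\zeta=(\zeta_0,\xi)$. We let $Y_a$ and $Y_a'$ be the spaces with norms $|g|_a$ and $|g|_a'=|\jv^{-1}g|_a$. Pointwise statements hold almost everywhere. We write $A\lesssim B$ if $A\le CB$, with $C$ depending only on the fixed data of the statement at hand. We use the interpolation inequality
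\begin{equation}\label{eq:interp}
\sup_{B_r}|\nabla h|\lesssim r^{-1}\sup_{B_r}|h|+r^{k-1}\sup_{B_r}|\nabla^kh|,\qquad k\ge2,
\end{equation}
which also holds for functions with values in a Banach space.

\section{Preliminaries}\label{sec:prelim}

\subsection{The collision operator}
For hard spheres in three dimensions $Q^+$ is symmetric, and $\m Q(f,g)=0$. Since $e^{-a|v|^2}$ is a Maxwellian,
\begin{equation}\label{eq:bilinear}
|Q^+(f,g)|_a'+|f\nu_g|_a'\lesssim|f|_a|g|_a .
\end{equation}
Substituting $v_*=v+s\omega+w$ with $w\perp\omega$ gives Carleman's formula
\begin{equation}\label{eq:carleman}
Q^+(f,g)(v)=\int_{\mathbb S^2}\Big(\int_\R|s|f(v+s\omega)\dd s\Big)\Big(\int_{\omega^\perp}g(v+w)\dd w\Big)\dd\omega .
\end{equation}
Suppose $|g|_b\le1$. Then the last factor is $O(e^{-b(v\cdot\omega)^2})$, and polar coordinates give
\begin{equation}\label{eq:kernel}
|Q^+(f,g)(v)|+|g\nu_f(v)|\lesssim\int\big(|v-w|^{-1}+\langle w\rangle\big)|f(w)|\dd w .
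\end{equation}
If also $|f|_a\le1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:half}
|Q^+(f,g)|+|g\nu_f|\lesssim\|f\|_{L^1}^{1/2}.
\end{equation}
In that case the first factor in \eqref{eq:carleman} is $O\big((1+|v\cdot\omega|)e^{-a|v|^2+a(v\cdot\omega)^2}\big)$. If $a<b$, integration in $\omega$ gives
\begin{equation}\label{eq:grad}
|Q^+(f,g)|+|g\nu_f|\lesssim\jv^{-1}e^{-a|v|^2}.
\end{equation}

Fix $U\in\mathcal U_a$ and put $M=M_U$. The linearised operator is
\[
Lg=L_Ug=2Q(M,g)=Kg-\nu g,\qquad Kg=2Q^+(g,M)-M\nu_g,\qquad\nu=\nu_M\approx\jv .
\]
Let $H=L^2(M^{-1}\dd v)$, and let $H_\pm$ have norm $\|g\|_\pm=\|\nu^{\pm1/2}g\|_H$. We use the following classical facts \cite[Chapter 7]{CIP}. The operator $K$ is bounded and self-adjoint on $H$. The kernel of $L$ is $M\operatorname{span}\{1,v,|v|^2\}$. If $\Pi$ is the orthogonal projection onto this kernel, then
\begin{equation}\label{eq:gap}
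-(Lg,g)_H=\frac14\iiint|(v-v_*)\cdot\omega|\,MM_*\,|\psi'+\psi_*'-\psi-\psi_*|^2\gtrsim\|g-\Pi g\|_+^2,\qquad g=M\psi .
\end{equation}

Put $a'=3/(8T)$, so that $a<a'$ and $Y_{a'}\subset H_+$. Split
\[
K=K^\flat+K^\sharp,\qquad K^\flat=\one_{|v|\le V}K .
\]
By \eqref{eq:grad} with $b=7/(16T)$, we can fix $V$ so large that
\begin{equation}\label{eq:split}
\nu^{-1}K^\sharp\ \text{ has norm at most $\tfrac12$ on each of }Y_a,\ Y_{a'}\text{ and }H .
\end{equation}
By \eqref{eq:kernel}, $K^\flat$ maps both $Y_a$ and $H$ boundedly into the bounded functions supported in $\{|v|\le V\}$. All constants are uniform for $U$ in a compact subset of $\mathcal U_a$.

\begin{lemma}\label{lem:inverse}
For $U\in\mathcal U_a$, the operator $L_U$ is an isomorphism from $\{g\in Y_a:\m g=0\}$ onto $\{S\in Y_a':\m S=0\}$. Its inverse depends smoothly on $U$.
\end{lemma}

The proof is in Appendix~\ref{app:inverse}.

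\subsection{The Chapman--Enskog terms}\label{sec:CE}
A \emph{differential polynomial of weight $n$} is a finite sum of terms
\[
c(U)\,\partial_x^{\alpha_1}U_{i_1}\cdots\partial_x^{\alpha_r}U_{i_r},\qquad|\alpha_j|\ge1,\quad\textstyle\sum_j|\alpha_j|=n,
\]
with $c$ smooth on $\mathcal U_a$. Set $\CE_0=M_U$. Once $\CE_k$ is known, define
\[
\Phi_k=-\operatorname{div}_x\m(v\CE_k),\qquad D_k\mathscr G=\sum_\alpha\frac{\partial\mathscr G}{\partial(\partial_x^\alpha U)}\cdot\partial_x^\alpha\Phi_k .
\]
Thus $D_k$ is the time derivative along $\partial_tU=\Phi_k$. The next term is defined by $\m\CE_{n+1}=0$ and
\begin{equation}\label{eq:rec}
L_U\CE_{n+1}=\sum_{j+k=n}D_k\CE_j+v\cdot\nabla_x\CE_n-\sum_{\substack{j+k=n+1\\ j,k\ge1}}Q(\CE_j,\CE_k).
\end{equation}
The moments of the right-hand side are $\Phi_n-\Phi_n=0$. So by Lemma~\ref{lem:inverse} and \eqref{eq:bilinear}, each $\CE_n$ is a well-defined differential polynomial of weight $n$ with coefficients in $Y_a$. By uniqueness it does not depend on $a$.

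\section{Toolbox}\label{sec:tools}

\subsection{The frozen equation}
For $\Omega\subset\R^4$ set
\[
\|g\|_{X_a(\Omega)}=\big|\,\|g(\cdot,v)\|_{L^2(\Omega)}\big|_a,\qquad
\|g\|_{X_a'(\Omega)}=\big|\,\|g(\cdot,v)\|_{L^2(\Omega)}\big|_a' .
\]
We omit $\Omega$ when it is $\R^4$. The bounds \eqref{eq:bilinear}, \eqref{eq:kernel} and \eqref{eq:grad} come from positive kernels. By Minkowski's inequality they therefore remain valid when one argument is measured in $L^2_z$ and the other in $L^\infty_z$.

\begin{proposition}\label{prop:linear}
Let $U\in\mathcal U_a$ and $0<\lambda\le1$. Suppose $g\in X_a$ and $S\in X_a'$ satisfy $(\T-L)g=S$, and that the spectrum of $g$ lies in $\{|\zeta|\ge\lambda\}$. Then
\[
\|g\|_{X_a}\lesssim\lambda^{-1}\|S\|_{X_a'}+\lambda^{-2}\|\m S\|_{L^2}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: Splitting.} For fixed $v$, the operator $(\T+\nu)^{-1}$ has norm at most $1/\nu(v)$ on $L^2(\R^4)$. By the choice of $V$, a Neumann series defines $J=(\T+\nu-K^\sharp)^{-1}$ as a bounded operator $X_a'\to X_a$ and $X_{a'}'\to X_{a'}$. It commutes with Fourier multipliers in $z$. We have $g=g_1+g_2$, where $g_1=JS$ and $g_2=JK^\flat g$. These satisfy
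\begin{equation}\label{eq:g12}
\|g_1\|_{X_a}\lesssim\|S\|_{X_a'},\qquad(\T-L)g_1=S-K^\flat g_1,\qquad(\T-L)g_2=K^\flat g_1 .
\end{equation}
Moreover $g_2\in X_{a'}\subset L^2(\R^4;H_+)$, and its spectrum lies in $\{|\zeta|\ge\lambda\}$.

\textit{Step 2: A fixed frequency.} Let $w=\hat g_2(\zeta)$, $w^\perp=w-\Pi w$, $h=K^\flat\hat g_1(\zeta)$ and $\mu=\min(1,|\zeta|)$. Then
\[
i(\zeta_0+v\cdot\xi)w-Lw=h .
\]
We take the inner product with $w$ in $H$, pass to real parts and use \eqref{eq:gap}:
\begin{equation}\label{eq:energy}
\|w^\perp\|_+^2\lesssim\|h\|_-\|w^\perp\|_++|\m h|\,\|\Pi w\|_H .
\end{equation}
A product of non-zero polynomials is non-zero, and the range of $\Pi$ has finite dimension. Hence $\|(\zeta_0+v\cdot\xi)\Pi w\|_-\gtrsim|\zeta|\,\|\Pi w\|_H$. Using the equation and $\nu\approx\jv$, we get
\[
|\zeta|\,\|\Pi w\|_H\lesssim\|h\|_-+(1+|\zeta|)\|w^\perp\|_+,\qquad\text{so}\qquad\mu\|\Pi w\|_H\lesssim\|h\|_-+\|w^\perp\|_+ .
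\]
Inserting this into \eqref{eq:energy} gives $\|w^\perp\|_+\lesssim\|h\|_-+\mu^{-1}|\m h|$. Therefore
\[
\|w\|_H\lesssim\mu^{-1}\|h\|_-+\mu^{-2}|\m h| .
\]

\textit{Step 3: The conservation laws.} Taking moments of the equation for $g_1$ in \eqref{eq:g12}, we find
\[
|\m h|\lesssim|\m\hat S|+|\zeta|\,n(\zeta),\qquad n(\zeta)=\int\jv^3|\hat g_1(\zeta,v)|\dd v .
\]
We use this for $|\zeta|\le1$, and $|\m h|\lesssim\|h\|_-$ for $|\zeta|>1$. For all $|\zeta|\ge\lambda$ this gives
\[
\|w\|_H\lesssim\lambda^{-1}(\|h\|_-+n)+\lambda^{-2}|\m\hat S| .
\]
The $L^2_\zeta$ norms of $\|h\|_-$ and $n$ are $O(\|g_1\|_{X_a})$. By Plancherel's theorem, $\|g_2\|_{L^2(\R^4;H)}$ obeys the claimed bound. Finally $g_2=J(K^\flat g_1+K^\flat g_2)$, and \eqref{eq:kernel} gives $\|K^\flat g_2\|_{X_a}\lesssim\|g_2\|_{L^2(\R^4;H)}$.
\end{proof}

\subsection{From averaged to pointwise bounds}

\begin{lemma}\label{lem:mix}
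Given $a,\Lambda>0$ there are $\theta\in(0,1)$ and $C$ with the following property. Let $\delta>0$, $\beta\in(0,1)$, $\tau=1+\log(1/\beta)$ and $\Omega=B_{5\tau^2}(z_0)$. Suppose that in $\Omega$
\[
\T F=Q(F,F),\quad\T G=Q(G,G)+r,\quad|F|_a+|G|_a\le\Lambda,\quad\nu_F\ge\Lambda^{-1},\quad|F-G|_a\le\delta,
\]
and that $\|F-G\|_{L^1(\Omega\times\R^3)}+\|r\|_{L^\infty(\Omega\times\R^3)}\le\delta\beta$. Then $|F-G|_{a/2}\le C\delta\beta^\theta$ in $B_1(z_0)$.
\end{lemma}

\begin{proof}
Let $h=(F-G)/\delta$ and $I(z)=\|h(z,\cdot)\|_{L^1}\lesssim1$. Then
\[
\T h+\nu_Fh=Q^+(h,F+G)-G\nu_h-r/\delta .
\]
For $|v|\le\tau$ and $z\in B_{1+2\tau^2}(z_0)$, Duhamel's formula and \eqref{eq:half} give
\begin{equation}\label{eq:duh}
|h(z,v)|\lesssim e^{-\tau/\Lambda}+\beta+\int_0^\tau I^{1/2}\big(z-s(1,v)\big)\dd s .
\end{equation}
For $|v|>\tau$ we use $|h|\le e^{-a|v|^2}$. We integrate in $v$ and, for $s\ge s_0$, change variables to $y=x-sv$:
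\[
I(z)\lesssim e^{-a\tau^2/2}+\tau^3\big(e^{-\tau/\Lambda}+\beta+s_0\big)+s_0^{-3}\int_\Omega I^{1/2}.
\]
The last integral is $O(\tau^4\beta^{1/2})$. With $s_0=\beta^{1/8}$ we obtain $I\lesssim\beta^{\theta_1}$ in $B_{1+2\tau^2}(z_0)$, for some $\theta_1>0$. Inserting this into \eqref{eq:duh} gives $|h|\lesssim\beta^{2\theta}$ in $B_1(z_0)\times\R^3$, for some $\theta>0$. We conclude by taking the geometric mean with $|h|\le e^{-a|v|^2}$.
\end{proof}

\section{The decay inequality}\label{sec:decay}
Assume the hypotheses of Theorem~\ref{thm:near}, and put
\[
\sigma=\delta+R^{-1/2},\qquad\lambda=\sigma^{1-\eta},\qquad\varrho=\tfrac12\sigma^{-2}\le\tfrac12R .
\]
Fix a point of $B_{R/2}$ and translate it to the origin. With $M=M_{\bar U}$, $L=L_{\bar U}$ and $f=F-M$, we have
\[
(\T-L)f=Q(f,f)\quad\text{and}\quad|f|_a\le\delta\qquad\text{in }B_\varrho .
\]

\begin{proposition}\label{prop:decay}
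Let $k\ge1$. If $\sigma$ is small enough, there is a function $p$ on $\R^4\times\R^3$, with spectrum in $\{|\zeta|\le C\lambda\}$, such that
\[
|p|_a\le C\delta\ \text{ in }\R^4,\qquad|f-p|_{a/2}\le C\delta\sigma^k\ \text{ in }B_{\varrho/4}.
\]
The constant and the smallness of $\sigma$ depend only on $a,\eta,\mathcal K,k$.
\end{proposition}

\begin{proof}
Let $l>4$ be a large integer, to be chosen at the end, and let $j_*=\lceil(l+4)/\eta\rceil$. For $0\le j\le j_*$ put
\[
\lambda_j=8^j\lambda,\qquad r_j=\varrho\Big(1-\frac j{2j_*}\Big).
\]
Let $P_\mu$ be the Fourier multiplier in $z$ with symbol $\chi_0(\zeta/\mu)$, where $\chi_0\in C_c^\infty(B_2)$ equals $1$ on $B_1$. It is bounded on $L^2$ and on $L^\infty$, uniformly in $\mu$.

\textit{Step 1: Improving the approximation.} We construct functions $p_j$, starting from $p_0=0$, with spectrum in $\{|\zeta|\le\lambda_j\}$ and with $|p_j|_a\lesssim\delta$. We claim that the errors $E_j=\|f-p_j\|_{X_a(B_{r_j})}$ satisfy
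\begin{equation}\label{eq:decay}
E_{j+1}\lesssim\Big(\frac\delta\lambda+\frac1{\varrho\lambda^2}\Big)E_j+\delta\sigma^l\lesssim\sigma^\eta E_j+\delta\sigma^l .
\end{equation}

Suppose $p_j$ is given. Choose $\chi\in C_c^\infty(B_{r_j})$ equal to $1$ on $B_{r_{j+1}}$, with $|\nabla^i\chi|\lesssim_i\varrho^{-i}$. Then $g=\chi(f-p_j)$ solves, in the whole space,
\[
(\T-L)g=\chi\,Q(f+p_j,f-p_j)+(\T\chi)(f-p_j)+\chi b_j,\qquad b_j:=Q(p_j,p_j)-(\T-L)p_j .
\]
The spectrum of $b_j$ lies in $\{|\zeta|\le2\lambda_j\}$. By \eqref{eq:bilinear} and Bernstein's inequality, $|b_j|_a'\lesssim\delta$.

Write $\chi=P_{\lambda_j}\chi+\chi^\natural$. For every $i$ we have $\|\chi^\natural\|_{L^2}\lesssim_i\varrho^2(\varrho\lambda)^{-i}$. Since $\varrho\lambda\ge1/(2\sigma)$, it follows that $\|\chi^\natural\|_{L^2}\lesssim\sigma^{l+2}$. The product $(P_{\lambda_j}\chi)b_j$ has spectrum in $\{|\zeta|\le4\lambda_j\}$, so it is annihilated by $1-P_{4\lambda_j}$. Hence
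\[
(\T-L)(1-P_{4\lambda_j})g=(1-P_{4\lambda_j})S,\qquad S=\chi\,Q(f+p_j,f-p_j)+(\T\chi)(f-p_j)+\chi^\natural b_j .
\]
The first term of $S$ has zero moments. Therefore
\[
\|S\|_{X_a'}\lesssim(\delta+\varrho^{-1})E_j+\delta\sigma^{l+2},\qquad\|\m S\|_{L^2}\lesssim\varrho^{-1}E_j+\delta\sigma^{l+2}.
\]
Define $p_{j+1}=p_j+P_{4\lambda_j}g$. It has the required spectrum and size, and $f-p_{j+1}=(1-P_{4\lambda_j})g$ in $B_{r_{j+1}}$. Proposition~\ref{prop:linear} now gives \eqref{eq:decay}.

Since $E_0\lesssim\delta\varrho^2\le\delta\sigma^{-4}$, the function $p=p_{j_*}$ and the error $e=f-p$ satisfy
\begin{equation}\label{eq:L2small}
\|e\|_{X_a(B_{\varrho/2})}\lesssim\delta\sigma^l .
\end{equation}

\textit{Step 2: The pointwise bound.} Let $b=b_{j_*}$. The function $G=M+p$ solves $\T G=Q(G,G)-b$. In $B_\varrho$ we have
\[
b=(\T-L)e-Q(f+p,e).
\]
Take a mollifier $\tilde\phi$ of an order $i$ with $(1-\eta)(i+1)\ge l$. By the last identity and \eqref{eq:L2small}, $|\tilde\phi*b|_a'\lesssim\delta\sigma^l$ in $B_{\varrho/2-1}$. By Taylor's formula and Bernstein's inequality, $|b-\tilde\phi*b|_a'\lesssim\delta\lambda^{i+1}\le\delta\sigma^l$. Thus $|b|\lesssim\delta\sigma^l$ in $B_{\varrho/2-1}$. Moreover \eqref{eq:L2small} gives $\|e\|_{L^1(B_{\varrho/2}\times\R^3)}\lesssim\delta\sigma^{l-4}$.

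For small $\sigma$, the quantities $|F|_a$, $|G|_a$ and $1/\nu_F$ are bounded in terms of $a$ and $\mathcal K$ only. We apply Lemma~\ref{lem:mix}, with $\beta\approx\sigma^{l-4}$, around each point of $B_{\varrho/4}$. The balls involved have radius $O(\log^2\sigma)$, which is much smaller than $\varrho$. We obtain $|e|_{a/2}\lesssim\delta\sigma^{\theta(l-4)}$ in $B_{\varrho/4}$, with $\theta$ independent of $l$. It remains to choose $l\ge4+k/\theta$.
\end{proof}

\section{Normal solutions: the near-equilibrium case}\label{sec:near}
We prove Theorem~\ref{thm:near}. We keep the setting of Section~\ref{sec:decay}, and take $p$ from Proposition~\ref{prop:decay} with $k=N+1$.

For a smooth function $h$ on $B_{\varrho/8}$, with values in $Y_{a/2}$, $Y_{a/2}'$ or $\R^5$, we write $h\in O_j$ if
\[
|\partial^\alpha h|\lesssim_\alpha\delta\lambda^{\min(j+|\alpha|,\,N+1)}\qquad\text{for all }\alpha\in\N^4,
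\]
in the norm of the target space. A derivative maps $O_j$ to $O_{j+1}$. Since $\delta\le\lambda$, a bounded bilinear map sends $O_j\times O_k$ to $O_{j+k+1}$.

If $U-\bar U\in O_0$ and $c$ is smooth, then $c(U)-c(\bar U)\in O_0$. In that case multiplication by $c(U)$ preserves each $O_j$, and every differential polynomial of weight $n\ge1$ in $U$ belongs to $O_n$.

\subsection{The mollified solution}
Let $G=\phi*F$, so that $U=\m G$. Let $P=M+p$. By Bernstein's inequality $p\in O_0$. Since $\phi$ has order $N$,
\[
G-P=\phi*(f-p)+(\phi*p-p)\in O_{N+1}.
\]
Hence $G-M\in O_0$ and $U-\bar U\in O_0$, which proves \eqref{eq:n1}. For small $\lambda_0$, the values of $U$ stay in a fixed compact subset of $\mathcal U_a$. We also obtain
\begin{equation}\label{eq:FG}
|F-G|_{a/2}\lesssim\delta\lambda^{N+1}.
\end{equation}

The residual $r=\T G-Q(G,G)$ can be written as
\[
r=\phi*\big(Q(F,F)-Q(P,P)\big)+\big(\phi*Q(P,P)-Q(P,P)\big)+\big(Q(P,P)-Q(G,G)\big).
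\]
Each term lies in $O_{N+1}$. For the middle one, note that $Q(P,P)=Lp+Q(p,p)$ has size $O(\delta)$ and spectrum in $\{|\zeta|\le C\lambda\}$.

Put $W=G-M_U\in O_0$. Then $\m W=0$, and
\begin{equation}\label{eq:W}
L_UW=\T G-Q(W,W)-r,\qquad\partial_tU=-\operatorname{div}_x\m(vG).
\end{equation}

\subsection{The expansion}
We show by induction that
\[
W_n:=G-\sum_{j=0}^n\CE_j[U]\in O_{n+1}\qquad\text{for }0\le n\le N .
\]
For $n=0$, the right-hand side of the first equation in \eqref{eq:W} lies in $O_1$, and Lemma~\ref{lem:inverse} gives $W\in O_1$.

Suppose the claim holds up to some $n<N$. For $i\le n$, the second equation in \eqref{eq:W} gives
\[
\partial_tU-\sum_{k\le i}\Phi_k=-\operatorname{div}_x\m(vW_i)\in O_{i+2}.
\]
The derivative of $\CE_j$ with respect to $\partial_x^\alpha U$ has weight $j-|\alpha|$. So the chain rule, with $i=n-j$, shows that
\[
\partial_t\CE_j[U]-\sum_{k\le n-j}D_k\CE_j\in O_{n+2}.
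\]
Consequently, modulo $O_{n+2}$,
\[
\T G\equiv\sum_{j+k\le n}D_k\CE_j+\sum_{j\le n}v\cdot\nabla_x\CE_j,\qquad
Q(W,W)\equiv\sum_{\substack{j+k\le n+1\\ j,k\ge1}}Q(\CE_j,\CE_k),\qquad r\equiv0 .
\]
We sum \eqref{eq:rec} over the indices $0,\dots,n$ and subtract the result from \eqref{eq:W}. This gives $L_UW_{n+1}\in O_{n+2}$. As $\m W_{n+1}=0$, Lemma~\ref{lem:inverse} completes the induction. The case $n=N$ and \eqref{eq:FG} prove \eqref{eq:n2}.

\subsection{The first-order law}
Since $\partial_tU=\Phi_0-\operatorname{div}_x\m(vW)$, the case $n=0$ of \eqref{eq:rec} gives
\[
\T G=L_U\CE_1-\partial_UM_U\cdot\operatorname{div}_x\m(vW)+\T W .
\]
By \eqref{eq:W} and Lemma~\ref{lem:inverse},
\[
|W-\CE_1[U]|_{a/2}\lesssim|\nabla W|_{a/2}+\delta|W|_{a/2}+\delta\lambda^{N+1}.
\]
For $z\in B_1$ we apply \eqref{eq:interp}, with $k=N+1$, on the ball $B_{\lambda^{-1/2}}(z)\subset B_{\varrho/8}$:
\[
|\nabla W(z)|_{a/2}\lesssim\lambda^{1/2}\sup_{B_{\lambda^{-1/2}}(z)}|W|_{a/2}+\lambda^{-N/2}\delta\lambda^{N+1}.
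\]
By \eqref{eq:FG} we may replace $W$ by $F-M_U$ in the resulting estimate, and \eqref{eq:n3} follows. The origin was an arbitrary point of $B_{R/2}$, so Theorem~\ref{thm:near} is proved. \qed

\section{Normal solutions: the far-from-equilibrium case}\label{sec:far}
In this section $F$ solves $\T F=Q(F,F)$ and satisfies \eqref{eq:H}, and constants depend only on $\Lambda$ unless stated otherwise. The bounds \eqref{eq:H} imply $1\lesssim\nu_F\lesssim\jv$.

\subsection{Entropy production}
The entropy production is
\[
D=D(F)=\frac14\iiint|(v-v_*)\cdot\omega|\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\omega\dd v_*\dd v\ \ge0 .
\]
The inequality $(x-y)^2\le(x+y)(x-y)\log(x/y)$ and Cauchy--Schwarz give
\begin{equation}\label{eq:QD}
\|Q(F,F)\|_{L^1_v}\le\iiint|(v-v_*)\cdot\omega|\,|F'F_*'-FF_*|\lesssim D^{1/2}.
\end{equation}

\begin{lemma}\label{lem:entropy}
If $F$ is such a solution in $B_R$, then $\int_{B_{3R/4}}D\dd z\lesssim R^3$.
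\end{lemma}

\begin{proof}
For small $s>0$ let $F_s=F+se^{-|v|^2}$. Then $\T F_s=Q(F,F)$ and $|\log F_s|\lesssim|\log s|+\jv^2$. By the chain rule and \eqref{eq:bilinear},
\[
\partial_t\int F_s\log F_s\dd v+\operatorname{div}_x\int vF_s\log F_s\dd v=-D(F_s)+O(s|\log s|).
\]
The two integrals on the left are bounded uniformly in $s$. We test with a cutoff at scale $R$, let $s\to0$ and use Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:lower}
There are $\beta_1,c,C>0$ such that, if $F$ is such a solution in $B_{12}(z_0)$ and $\int_{B_{12}(z_0)}D\dd z\le\beta_1$, then $F\ge ce^{-C|v|^2}$ in $B_1(z_0)$.
\end{lemma}

This is proved in Appendix~\ref{app:lower}.

\subsection{Small entropy production implies small oscillation}

\begin{proposition}\label{prop:osc}
Let $a_1=1/(10\Lambda)$. There are $\vartheta,\ell_0>0$ and a compact set $\mathcal K\subset\mathcal U_{a_1}$ with the following property. If $\ell\ge\ell_0$, $F$ is such a solution in $B_{2\ell}$, and
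\[
\int_{B_{2\ell}}D\dd z\le\ell^{-20},
\]
then there is $\bar U\in\mathcal K$ with $|F-M_{\bar U}|_{a_1}\le\ell^{-\vartheta}$ in $B_{\sqrt\ell}$.
\end{proposition}

\begin{proof}
\textit{Step 1: $\log F$ is nearly a collision invariant.} By Lemma~\ref{lem:lower}, $F\ge M_0:=ce^{-C|v|^2}$ in $B_{3\ell/2}$. Hence $\psi=\log F$ satisfies $|\psi|\lesssim\jv^2$ there. Let
\[
q(z,v)=\mathsf a(z)+\mathsf b(z)\cdot v+\mathsf c(z)|v|^2
\]
be the orthogonal projection of $\psi(z,\cdot)$ onto $\operatorname{span}\{1,v,|v|^2\}$ in $L^2(\{|v|\le1\})$. Its coefficients are bounded.

We have $(x-y)\log(x/y)\ge\min(x,y)\log^2(x/y)$, and both $FF_*$ and $F'F_*'$ are at least $M_0M_{0*}$. So \eqref{eq:gap}, for the Maxwellian $M_0$, provides a collision invariant $q_0$ with $\int(\psi-q_0)^2M_0\dd v\lesssim D$. Since $q-q_0$ is the projection of $\psi-q_0$, and norms in finite dimension are equivalent,
\begin{equation}\label{eq:psiq}
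\int(\psi-q)^2M_0\dd v\lesssim D .
\end{equation}
For $|v|\le1$ the function $\T\psi=Q(F,F)/F$ is bounded, and \eqref{eq:QD} gives
\begin{equation}\label{eq:Tpsi}
\int_{|v|\le1}|\T\psi|\dd v\lesssim D^{1/2}.
\end{equation}

\textit{Step 2: Mollification.} We use the averaging lemma \cite{GLPS}: if $g$ and $\T g$ belong to $L^2(\R^4\times\{|v|\le1\})$, then the averages of $g$ against bounded functions of $v$ are bounded in $H^{1/2}(\R^4)$ by these two norms. Apply it to $\psi$ times a cutoff at unit scale. It shows that $\mathsf a,\mathsf b,\mathsf c$ are uniformly bounded in $H^{1/2}(B_2(z))$ for $z\in B_\ell$.

Let a tilde denote convolution with a standard mollifier at scale $1/\ell$. For $z\in B_\ell$ we then have
\begin{equation}\label{eq:moll}
\big\|(\mathsf a,\mathsf b,\mathsf c)-(\tilde{\mathsf a},\tilde{\mathsf b},\tilde{\mathsf c})\big\|_{L^2(B_1(z))}\lesssim\ell^{-1/2}.
\end{equation}
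Now $\T\tilde q=\widetilde{\T\psi}-\T(\tilde\psi-\tilde q)$. So \eqref{eq:psiq} and \eqref{eq:Tpsi} give, for $|\alpha|\le2$ and $z\in B_\ell$,
\[
\int_{|v|\le1}|\partial^\alpha\T\tilde q(z,v)|\dd v\lesssim\ell^7\int_{B_1(z)}D^{1/2}\lesssim\ell^{-3}.
\]
The function $\T\tilde q$ is a cubic polynomial in $v$. Comparing coefficients, we see that the quantities
\begin{equation}\label{eq:system}
\partial_t\tilde{\mathsf a},\qquad\nabla_x\tilde{\mathsf a}+\partial_t\tilde{\mathsf b},\qquad
\partial_t\tilde{\mathsf c}\,\delta_{ij}+\tfrac12(\partial_i\tilde{\mathsf b}_j+\partial_j\tilde{\mathsf b}_i),\qquad\nabla_x\tilde{\mathsf c}
\end{equation}
are $O(\ell^{-3})$ in $B_\ell$, together with their derivatives up to order two.

\textit{Step 3: Rigidity.} Every third derivative of $(\tilde{\mathsf a},\tilde{\mathsf b},\tilde{\mathsf c})$ is a linear combination of second derivatives of the quantities \eqref{eq:system}. We check this for each component.
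\begin{itemize}
\item Let $e_{ij}$ be the symmetric gradient of $\tilde{\mathsf b}$. The identity $\partial_j\partial_k\tilde{\mathsf b}_i=\partial_je_{ik}+\partial_ke_{ij}-\partial_ie_{jk}$, with the last two quantities, controls $\nabla_x^2\tilde{\mathsf b}$. The first two quantities control $\partial_t^2\tilde{\mathsf b}$. Every third derivative of $\tilde{\mathsf b}$ is a derivative of one of these.
\item For $\tilde{\mathsf a}$, the first quantity leaves only $\nabla_x^3\tilde{\mathsf a}$, which the second reduces to $\partial_t\nabla_x^2\tilde{\mathsf b}$.
\item For $\tilde{\mathsf c}$, the last quantity leaves only $\partial_t^3\tilde{\mathsf c}$, which the third reduces to $\partial_1\partial_t^2\tilde{\mathsf b}_1$.
\end{itemize}
By \eqref{eq:interp} with $k=3$, it follows that $|\nabla(\tilde{\mathsf a},\tilde{\mathsf b},\tilde{\mathsf c})|\lesssim\ell^{-1}$ in $B_\ell$. Put $\bar q(v)=\tilde q(0,v)$. Combining this gradient bound with \eqref{eq:psiq} and \eqref{eq:moll}, we obtain
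\begin{equation}\label{eq:qbar}
\int_{B_1(z)}\int|\psi-\bar q|\,M_0\dd v\dd z'\lesssim\ell^{-1/2}\qquad\text{for }z\in B_{2\sqrt\ell}.
\end{equation}

\textit{Step 4: Conclusion.} Since $\psi\le\log\Lambda-|v|^2/\Lambda$, estimate \eqref{eq:qbar} implies
\[
\int\big(\bar q-\log\Lambda+|v|^2/\Lambda\big)_+M_0\dd v\lesssim\ell^{-1/2}.
\]
The coefficients of $\bar q$ lie in a fixed bounded set. If the integral vanished, the coefficient of $|v|^2$ would be at most $-1/\Lambda$. By compactness, it is at most $-1/(2\Lambda)$ for large $\ell$. So $e^{\bar q}=M_{\bar U}$ is a Maxwellian of temperature at most $\Lambda$, and $\bar U$ lies in a fixed compact subset of $\mathcal U_{2a_1}$. In particular
\[
|F-M_{\bar U}|\lesssim e^{-2a_1|v|^2}\min(1,|\psi-\bar q|)\le e^{-2a_1|v|^2}M_0^{-s}\,\big(|\psi-\bar q|M_0\big)^s,\qquad s\in(0,1).
\]
Fix $s$ so small that $e^{-2a_1|v|^2}M_0^{-s}$ still has Gaussian decay. H\"older's inequality and \eqref{eq:qbar} give
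\[
\|F-M_{\bar U}\|_{L^1(B_1(z)\times\R^3)}\lesssim\ell^{-s/2}\qquad\text{for }z\in B_{2\sqrt\ell}.
\]
A ball of radius $O(\log^2\ell)$ is covered by $O(\log^8\ell)$ unit balls. Hence Lemma~\ref{lem:mix} applies around every point of $B_{\sqrt\ell}$, with weight $2a_1$, $G=M_{\bar U}$, $r=0$, $\delta\approx1$ and $\beta=\ell^{-s/4}$. This proves the proposition with $\vartheta=\theta s/8$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:far}}
We dilate $z$ by $R=1/\eps$. The solution then satisfies $\T F=Q(F,F)$ in $B_R$, and $\eps^n\CE_n[U^\eps]$ becomes $\CE_n[\phi*\m F]$. Put
\[
j=\max(10,3/\vartheta),\qquad\ell=\kappa^{-j},\qquad\gamma=24j .
\]
If $\ell>R/8$, we cover all of $B_{R/2}$ by $O(R^4)=O(\ell R^3)$ unit balls, and there is nothing to prove.

Otherwise, call $z\in B_{R/2}$ \emph{bad} if $\int_{B_{2\ell}(z)}D>\ell^{-20}$. By Lemma~\ref{lem:entropy}, a maximal $4\ell$-separated family of bad points has $O(\ell^{20}R^3)$ members. So the bad points are covered by $O(\ell^{24}R^3)=O(\kappa^{-\gamma}\eps^{-3})$ unit balls. Let $\Sigma$ be their union. It does not depend on $N$ or $\phi$.

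Let $z\in B_{R/2}\setminus\Sigma$ and let $\kappa$ be small. Proposition~\ref{prop:osc} provides $\bar U\in\mathcal K$ with
\[
|F-M_{\bar U}|_{a_1}\le\kappa^3\le\tfrac12\kappa^2\qquad\text{in }B_{4\kappa^{-4}}(z)\subset B_{\sqrt\ell}(z).
\]
We apply Theorem~\ref{thm:near} on this ball with $\delta=\kappa^2/2$ and $\eta=1/2$, so that $\lambda=\kappa$. Since $a=a_1/2$, estimates \eqref{eq:n1}--\eqref{eq:n3} give \eqref{eq:f1}--\eqref{eq:f3}, after scaling back, almost everywhere in a neighbourhood of $z$. Countably many such neighbourhoods cover the complement of $\Sigma$. \qed

\appendix

\section{Inversion of the linearised operator}\label{app:inverse}

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
By \eqref{eq:split}, the operator $J_0=(\nu-K^\sharp)^{-1}$ is bounded from $Y_a'$ to $Y_a$ and from $Y_{a'}'$ to $Y_{a'}$. Also $\nu-K^\sharp$ is injective on $H_+$.

Let $S\in Y_a'$ with $\m S=0$, and set $g_1=J_0S$. Then $-Lg_1=S-K^\flat g_1$. Thus $K^\flat g_1$ has zero moments, and it lies in $H$. By \eqref{eq:gap} and the Lax--Milgram lemma there is $g_2\in H_+$ with $-Lg_2=K^\flat g_1$. This equation reads $(\nu-K^\sharp)g_2=K^\flat(g_1+g_2)$, so that
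\[
g_2=J_0K^\flat(g_1+g_2)\in Y_{a'} .
\]
Hence $g_1+g_2\in Y_a$ solves $-L(g_1+g_2)=S$. We subtract an element of the kernel to make its moments vanish.

If $g\in Y_a$ and $Lg=0$, then $g=J_0K^\flat g\in Y_{a'}\subset H_+$. So $g=\Pi g$, and $\m g=0$ forces $g=0$.

Finally $U\mapsto M_U$ is smooth with values in $Y_a$. By \eqref{eq:bilinear}, $U\mapsto L_U$ is smooth in operator norm, and therefore so is its inverse.
\end{proof}

\section{The Gaussian lower bound}\label{app:lower}

\subsection{The gain term}

\begin{lemma}\label{lem:gain}
There are $\beta_0,c>0$, depending only on $\Lambda$, such that every function $f(v)$ satisfying \eqref{eq:H} and $D(f)\le\beta_0$ has $Q^+(f,f)\ge c$ for $|v|\le1$.
\end{lemma}

\begin{proof}
The Maxwellians satisfying \eqref{eq:H} form a compact family. Choose $c$ so that each of them has $Q^+(M,M)=M\nu_M\ge2c$ for $|v|\le1$.

Suppose the lemma fails for this $c$, along a sequence $f_n$ with $D(f_n)\to0$. We may assume that $f_n\rightharpoonup f$ weakly-$*$ in $L^\infty$. The limit satisfies \eqref{eq:H}, and $f_n\otimes f_n\rightharpoonup f\otimes f$. By \eqref{eq:QD}, $f'f_*'=ff_*$ almost everywhere. A non-negative, non-zero solution of this equation with finite mass and energy is a Maxwellian; this is Boltzmann's theorem, see \cite{Gol}.

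Put $h_n=f_n-f$, so that $Q^+(f_n,f_n)-Q^+(f,f)=Q^+(f_n+f,h_n)$. The integral of $h_n$ over a plane with normal $\omega$ is $O\big(\int_\R|\hat h_n(s\omega)|\dd s\big)$, where the hat now denotes the Fourier transform in $v$. By \eqref{eq:carleman}, for $|v|\le1$,
\[
|Q^+(f_n+f,h_n)(v)|\lesssim\int_{\R^3}|\hat h_n(\xi)|\,|\xi|^{-2}\dd\xi .
\]
The right-hand side tends to zero. Indeed $\hat h_n\to0$ pointwise and boundedly, while the region $|\xi|>A$ contributes $O(A^{-1/2}\|h_n\|_{L^2})$. So $Q^+(f_n,f_n)\ge c$ on the unit ball for large $n$, a contradiction.
\end{proof}

Write $\one_r$ for the indicator function of $\{|v|\le r\}$. For $0<\xi\le1$,
\begin{equation}\label{eq:spread}
Q^+(\one_r,\one_r)(v)\gtrsim\xi^3r^4\qquad\text{if }|v|^2\le(2-\xi)r^2 .
\end{equation}
By scaling it suffices to take $r=1$. With $\mu=v\cdot\omega$, formula \eqref{eq:carleman} gives
\[
Q^+(\one_1,\one_1)(v)\ge\pi\int_{\mathbb S^2}(1-\mu^2)_+\,(1-|v|^2+\mu^2)_+\dd\omega .
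\]
If $|v|\le1$, the integrand is at least $\sin^2\alpha\cos^2\alpha$, where $\alpha$ is the angle between $v$ and $\omega$. If $|v|^2=2-\xi_1$ with $\xi\le\xi_1\le1$, it is at least $\xi_1^2/9$ on the set $\{\xi_1/3\le1-\mu^2\le2\xi_1/3\}$, which has measure $\gtrsim\xi_1$. This proves \eqref{eq:spread}.

\subsection{Proof of Lemma~\ref{lem:lower}}
Take $z_0=0$. Since $\nu_F\lesssim\jv$, Duhamel's formula gives
\begin{equation}\label{eq:duhlow}
F(z,v)\ge e^{-C\jv\tau}\int_0^\tau Q^+(F,F)\big(z-s(1,v),v\big)\dd s
\end{equation}
whenever the segment lies in $B_{12}$.

\textit{Step 1: Small velocities.} Let $Z=\{z\in B_{12}:D>\beta_0\}$, so that $|Z|\le\beta_1/\beta_0$. For $z\in B_{10}$, the change of variables $y=x-sv$ gives
\[
\int_{|v|\le1}\int_{1/2}^1\one_Z\big(z-s(1,v)\big)\dd s\dd v\le8|Z| .
\]
Thus the inner integral is at most $1/4$ for $v$ in a subset $E(z)$ of the unit ball whose complement there has measure at most $32|Z|$. By Lemma~\ref{lem:gain} and \eqref{eq:duhlow}, $F(z,\cdot)\gtrsim\one_{E(z)}$. By \eqref{eq:spread} and \eqref{eq:half}, for $|v|\le1$,
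\[
Q^+(\one_E,\one_E)\ge Q^+(\one_1,\one_1)-2Q^+(\one_1-\one_E,\one_1)\ge c-C|Z|^{1/2}.
\]
This is bounded below if $\beta_1$ is small. A second use of \eqref{eq:duhlow} gives $F\ge c_0\one_1$ in $B_8$, for some $c_0>0$.

\textit{Step 2: Spreading.} Set $r_0=1$ and $r_{j+1}^2=(2-2^{-j})r_j^2$, so that $2^j\lesssim r_j^2\le2^j$. Suppose $F\ge c_j\one_{r_j}$ in some ball of $\R^4$. We use \eqref{eq:spread} with $\xi=2^{-j}$, and \eqref{eq:duhlow} with $\tau=2^{-j}$. They give
\[
F\ge c_{j+1}\one_{r_{j+1}},\qquad c_{j+1}=c\,16^{-j}c_j^2,
\]
in the concentric ball whose radius is smaller by $2^{-j}(1+r_{j+1})$. These losses add up to less than $7$, so all the bounds hold in $B_1$. The recursion gives $c_j\ge e^{-C2^j}$. As $r_j^2\approx2^j$, we conclude that $F\ge ce^{-C|v|^2}$ in $B_1$. \qed

\end{document}
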